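\documentclass[a4paper]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\textbf{The flow of any number of falling balls with special masses mixes polynomially}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Wojtkowski's system of $n$ falling balls in continuous time. For every $n\ge2$ and every $b>0$ we prove that the flow with masses $m_k=1/((b+k-1)(b+k))$ has polynomial decay of correlations for H\"older observables. This is deduced from the same statement for $n$ balls of arbitrary masses that fall side by side on a floor of finite mass. To our knowledge no rate of mixing was known for any system of three or more falling balls. The proof is a quantitative Hopf argument. It needs neither a Young tower nor an assumption on the complexity of the singularities.
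\end{abstract}

\section*{Introduction}

Statistical mechanics deals with systems of many interacting particles, but most mechanical models with a known rate of mixing have very few degrees of freedom. The falling balls of Wojtkowski \cite{W1} are a natural test case for this gap. They are $n$ point masses, stacked on a vertical half-line in a constant gravitational field, with elastic collisions between neighbours and at the floor. Sim\'anyi \cite{S1} showed that all relevant Lyapunov exponents are nonzero when $m_1>m_2\ge\dots\ge m_n$.

For two balls with $m_1>m_2$ much more is known. Ergodicity is due to Chernov \cite{C1} and to Liverani and Wojtkowski \cite{LW}. For an interval of mass ratios, B\'alint, Borb\'ely and N\'emedy Varga \cite{BBNV} built a Young tower and obtained polynomial mixing of the collision map. B\'alint and N\'emedy Varga \cite{BNV} then proved that the flow mixes rapidly for almost every ratio in this interval. They treated a larger range of ratios under an assumption on complexity.

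For three or more balls the existing results are qualitative. A preprint of Sim\'anyi \cite{S3}, building on \cite{S2}, states ergodicity for almost every decreasing mass vector. Wojtkowski \cite{W2} introduced a companion model, in which the balls fall next to each other on a moving floor, and proved its hyperbolicity. For special masses the stacked system unfolds to this model. Hofbauer-Tsiflakos \cite{HT} verified the Chernov--Sinai Ansatz for three balls with special masses. He also records Wojtkowski's observation that the unfolded singularities are properly aligned in the sense of \cite{LW}.

Two difficulties stand in the way of a rate when $n\ge3$. First, the usual approach in higher dimensions, as in \cite{BT}, assumes a bound on complexity, and none is available here. Second, a group of balls may lie on the floor with very little energy. Such a group is a fast chaotic system in its own right, so the number of collisions and the expansion per unit time are unbounded, while other directions expand at the ordinary speed.

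Here we prove polynomial mixing for the side by side model with any number of balls and arbitrary masses. It follows for the stacked model with the special masses, a one-parameter family in which $m_1/m_2$ takes every value above $1$. Several ingredients come from earlier work. The monotone quadratic form in energy--velocity coordinates is that of \cite{W1,W2}. The scheme of discarding double singularities and crossing a single aligned one is that of the local ergodic theorems \cite{SC,LW}. Our coarse graining is in the spirit of Chernov's Markov approximations \cite{C2}. In the flow direction we use the relation between time lags and symplectic area, as in \cite{KB,L}. The main new steps are a hyperbolicity estimate that is insensitive to fast subsystems (Lemma \ref{observe}) and a power saving bound for double singularities, proved by induction on the number of balls (Proposition \ref{double}).

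The result has two limitations. We do not treat general decreasing masses, so Wojtkowski's ergodicity conjecture is not settled here. Also, our exponent is small and presumably far from the truth. For $n=2$ it is weaker than the rate of \cite{BNV}, where that applies.

Section \ref{s:setup} describes the two models and Section \ref{s:results} states the theorems. Section \ref{s:splice} develops the hyperbolic estimates, Section \ref{s:corners} deals with double singularities, and Section \ref{s:proof} completes the proof. Some consequences are collected in Section \ref{s:ext}.

\section{Setup and notations}\label{s:setup}

\subsection{The two systems}

In the \emph{stacked system} the positions satisfy $0\le q_1\le\dots\le q_n$, we have $\ddot q_k=-1$ between collisions, and the energy is $\sum m_k(q_k+\dot q_k^2/2)$.

The \emph{side by side system} consists of particles $0,1,\dots,n$ on a line, with positions $x_j$, velocities $v_j$ and masses $\mu_j>0$, where $\sum\mu_j=1$. Particle $0$ is the \emph{floor} and is pushed upwards by a unit force. The others are the \emph{balls}. They collide elastically with the floor and pass freely through each other. We work in the frame of the centre of mass, so $v=(v_1,\dots,v_n)$ determines $v_0$. Put $d_k=x_k-x_0\ge0$ and $u_k=v_k-v_0$. In free flight $\dot v_k=-1$ and $\dot u_k=-1/\mu_0$. The phase space $\M$ is the level set
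\[ H=\sum_{k=1}^n\mu_kd_k+\frac12\sum_{j=0}^n\mu_jv_j^2=1 . \]
The flow $\Phi^t$ is defined almost everywhere and preserves the normalized Liouville measure $\nu$. The order of the balls divides $\M$ into $n!$ \emph{chambers}. The \emph{gaps} of a point are the distances between consecutive particles, the floor included.

\begin{lem}\label{unfold}
Let $\mu_1=\dots=\mu_n$ and $b=\mu_0/\mu_1$. Modulo relabelling of the balls, the side by side system is the stacked system with $m_k$ proportional to $1/((b+k-1)(b+k))$. The identification is linear on each chamber.
\end{lem}

\begin{proof}
Label the balls from below and put $M_k=\mu_0+k\mu_1$ and $q_k=\sum_{i<k}\mu_i(x_k-x_i)$. Then $q_1=\mu_0d_1$, $q_{k+1}-q_k=M_k(x_{k+1}-x_k)$ and $\ddot q_k=-1$. The $q_k/M_{k-1}$ are Jacobi coordinates, so $H=\sum m_k(q_k+\dot q_k^2/2)$ with $m_k=\mu_1/(M_{k-1}M_k)$. A collision with the floor reverses $\dot q_1$ and preserves the other $\dot q_k$. Exchanging two labels is the reflection in $\{q_k=q_{k+1}\}$ that preserves the kinetic energy, which is an elastic collision.
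\end{proof}

From now on we study the side by side system. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. The constants $C,c>0$ depend only on the masses and may change from line to line. For exponents, $\eps_1\ll\eps_2$ means that $\eps_1$ is chosen small enough in terms of $\eps_2$.

The scaling $(d,v,t)\mapsto(\lambda^2d,\lambda v,\lambda t)$ maps orbits to orbits. Hence measures on $\M$ can be estimated, up to constants, by Lebesgue volumes in $\{1\le H\le2\}$. In particular, the flux of collisions at relative speed $s$ has density $\lesssim s$ with respect to $ds$ and the remaining coordinates. The same is true for one ball passing another.

\subsection{Energy coordinates}

Write $i\prec k$ if particle $i$ is below ball $k$, so that $0\prec k$ always. Define
\begin{equation}\label{energy}
h_k=\mu_k\Bigl(d_k+\frac12\sum_{i\prec k}\mu_i(v_k-v_i)^2\Bigr),\qquad k=1,\dots,n.
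\end{equation}
Then $\sum h_k=H=1$, and $h$ is constant in free flight within a chamber. On each chamber $\nu$ is a multiple of Lebesgue measure in the coordinates $(h,v)$.

There are two kinds of \emph{events}. At a \emph{crossing}, a ball $j$ overtakes a ball $k$ with speed $w=v_j-v_k>0$, and
\begin{equation}\label{cross}
h_j\mapsto h_j+\kappa w^2,\qquad h_k\mapsto h_k-\kappa w^2,\qquad \kappa=\mu_j\mu_k/2 .
\end{equation}
At a \emph{collision}, a ball $k$ hits the floor with speed $s=-u_k>0$. Then $h$ does not change, and
\begin{equation}\label{coll}
h_k=\gamma s^2,\qquad v_k\mapsto v_k+\beta s,\qquad \gamma=\frac{\mu_0\mu_k}2,\quad\beta=\frac{2\mu_0}{\mu_0+\mu_k}.
\end{equation}
Both $0$ and $k$ are below the other balls at this moment, so \eqref{energy} gives
\begin{equation}\label{lower}
h_j\gtrsim s^2\quad\text{for all }j .
\end{equation}
The speed $w$ or $s$ of an event $e$ is denoted by $p_e$. We put $c_e=\kappa$ for a crossing and $c_e=\beta\gamma$ for a collision.

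\begin{lem}\label{basic}
There are constants $T,c_0>0$ such that the following hold for every orbit and every time interval $I$.
\begin{enumerate}
\item[(a)] If $|I|\ge T/2$, then every ball collides during $I$.
\item[(b)] $\sum_{e\in I}p_e\lesssim1+|I|$.
\item[(c)] If every ball collides during $I$, then some collision in $I$ has $s\ge c_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The velocities are bounded and $\dot v_k=-1$. This gives (a), and (b) for collisions. Between consecutive crossings of $j$ and $k$ the difference $v_j-v_k$ changes sign. So the sum of the two speeds is at most the sum of the jumps of $v_j$ and $v_k$ in between, and (b) follows for crossings.

For (c), number the balls in the order of their first collisions in $I$, and let $s_i$ be the speeds of these collisions. Let $E_i$ be the energy of the particles $0,\dots,i$ in their own centre of mass frame, just after the first collision of $i$. It is conserved until ball $i+1$ collides, so $E_{i+1}\lesssim E_i+s_{i+1}^2$. Since $E_0=0$ and $E_n=1$, some $s_i\gtrsim1$.
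\end{proof}

Collisions with $s\ge c_0$ are called \emph{strong}. A \emph{window} is a time interval of length $T$, and $I_i=[iT,(i+1)T]$. Every window contains a strong collision. For $\theta\in\mathbb R^n$ we put $|\theta|_0=\max|\theta_j-\theta_k|$. Adding a constant to all the $v_k$ moves a point along its orbit, and $|\cdot|_0$ ignores this direction.

\section{Statement of results}\label{s:results}

For $0<\alpha\le1$ let $\|f\|_\alpha$ be the largest of the $\alpha$-H\"older norms of $f$ on the chambers, in the variables $(d,v)$. No continuity is required at crossings or collisions.

\begin{thm}\label{main}
For every $n\ge2$ and all masses $\mu_0,\dots,\mu_n>0$ there are $a,C>0$ such that the side by side system satisfies
\[ \Bigl|\int g\cdot f\circ\Phi^t\,d\nu-\int g\,d\nu\int f\,d\nu\Bigr|\le C\|f\|_\alpha\|g\|_\alpha\,t^{-a\alpha} \]
for all $0<\alpha\le1$ and $t\ge1$.
\end{thm}

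By Lemma \ref{unfold} and scaling this contains the following.

\begin{thm}\label{stacked}
Let $n\ge2$, $b>0$ and
\[ m_k=\frac1{(b+k-1)(b+k)},\qquad k=1,\dots,n. \]
On every positive energy level the flow of $n$ stacked falling balls with these masses satisfies the estimate of Theorem \ref{main}, for all H\"older functions of the positions and velocities. In particular it is ergodic and mixing.
\end{thm}

Here $m_1/m_2=1+2/b$. For example, $b=1$ gives the masses $6:2:1$ for three balls and $30:10:5:3$ for four.

\section{Splicing orbits}\label{s:splice}

\subsection{Outline of our strategy}

In this section we join the past of one point to the future of a nearby point. For points at distance $\delta$ this is possible outside a set of measure about $\delta$. The main obstruction is that two balls reach the floor almost simultaneously, which we call a corner. In Section \ref{s:corners} we show that orbits with two corners have measure only $O(\delta^{1+c})$.

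In Section \ref{s:proof} we bound the correlation at time $t$ by the norm of a function $\varphi$ of mean zero. Up to an error $t^{-c}$, this function is constant along stable manifolds, unstable manifolds and the flow. We then connect two random points by a chain of $O(1/\delta)$ steps. A step that meets only one corner can be replaced by a detour. So the whole chain fails with probability $O(\delta^c)$, and $\varphi$ is small.

\subsection{The dissipation estimate}

A \emph{history} along an orbit segment is a function $\theta(t)\in\mathbb R^n$ such that $\theta_k$ is constant between the collisions of ball $k$. Let $\pi_e$ be the jump of $\theta_k$ if $e$ is a collision of $k$, and let $\pi_e=\theta_j-\theta_k$ if $e$ is a crossing of $j$ and $k$. The \emph{dissipation} on $I$ is $D(I)=\sum_{e\in I}p_e\pi_e^2$. We also put $\bar\theta=\la h,\theta\ra$ and
\[ N=\int_{\mathbb R}\min\Bigl\{\sum_{\theta_k>\lambda}h_k,\ \sum_{\theta_k<\lambda}h_k\Bigr\}^{1/2}d\lambda . \]
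Directly from the definition, for all $j,k$ and every real $\lambda_0$,
\begin{equation}\label{Nbounds}
\sqrt{\min(h_j,h_k)}\,|\theta_j-\theta_k|\le N\le\sum_i\sqrt{h_i}\,|\theta_i-\lambda_0| .
\end{equation}

\begin{lem}\label{observe}
(a) On any interval $I$, both $N$ and $\bar\theta$ vary by $O\bigl(\sqrt{(1+|I|)D(I)}\bigr)$.

(b) If $I$ is a window, then $N\lesssim\sqrt{D(I)}$ throughout $I$.
\end{lem}

\begin{proof}
By \eqref{cross} and \eqref{coll}, an event changes the two sums in the definition of $N$ by $O(p_e^2)$, and only for $\lambda$ in an interval of length $|\pi_e|$. So $N$ changes by $O(p_e|\pi_e|)$, and so does $\bar\theta$. Now (a) follows from Lemma \ref{basic}(b) and the Cauchy--Schwarz inequality.

For (b) it suffices to find one time at which $N\lesssim\sqrt D$. Let $k$ be the highest ball at the beginning of $I$. Its next collision, of speed $s$ say, lies in the first half of $I$. We evaluate everything just before this collision and prove that $\sqrt{h_j}\,|\theta_j-\theta_k|\lesssim\sqrt D$ for every $j\ne k$.

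Ball $j$ has crossed $k$, and neither has collided since their last crossing. Hence $w_j=v_j-v_k>0$ is the speed of that crossing, and
\begin{equation}\label{link}
d_j\le Tw_j,\qquad\sqrt{w_j}\,|\theta_j-\theta_k|\le\sqrt D .
\end{equation}
Let $\sigma$ be the largest of $s$ and the $w_i$ with $k\prec i\prec j$. By \eqref{energy}, $h_j\lesssim w_j+\sigma^2$. So we are done unless $w_j\le c\sigma^2$, where $c$ is as small as we like.

In that case choose $i$ with $w_i=\sigma$ if $\sigma>2s$, and put $i=k$ otherwise. Just after the collision ball $i$ has $u_i\ge\sigma/2$. Collisions of other balls only increase $u_i$, so $i$ does not collide for a time $\mu_0\sigma$. It approaches $j$ from below with speed $\gtrsim\sigma$, from a distance at most $cT\sigma^2$. Ball $j$ cannot collide while $i$ is below it. Therefore $i$ and $j$ cross, within $I$ and with speed $\gtrsim\sigma$, before either collides again. This gives $\sqrt\sigma\,|\theta_j-\theta_i^+|\lesssim\sqrt D$, where $\theta_i^+$ is the value after the collision. We also have $\sqrt\sigma\,|\theta_i^+-\theta_k|\lesssim\sqrt D$, by \eqref{link} if $i\ne k$ and by the term of the collision in $D$ if $i=k$. Since $h_j\lesssim\sigma$, the claim follows.
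\end{proof}

\subsection{Formal orbits}

Fix an orbit segment, the \emph{reference}, together with its list of events. A \emph{formal orbit} for this list is a solution of \eqref{cross} and \eqref{coll} with $\sum h_k=1$ and all speeds positive. It is determined by its initial state. It describes free flights and elastic collisions in the prescribed order, but heights and flight times may be negative. Its heights are given by \eqref{energy}, with the order $\prec$ of the reference.

\emph{If at each collision all other balls have positive height, then the formal orbit is a true orbit.} Indeed, heights are concave in free flight, so all flight times are then positive, and so are the heights in between. Its crossings may occur in a different order from those of the reference. This is harmless, because $j$ and $k$ cross exactly once whenever a collision of one is followed by a collision of the other. Thus the set of crossings is determined by the sequence of colliding balls and the chambers at the two ends.

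To construct formal orbits we replace $p^2$ in the equation of each event $e$ by $f_e(p)$. Here $f_e$ is the $C^1$ function that equals $p^2$ on $[p_e/2,2p_e]$ and is affine on either side, and $p_e$ is the speed of the reference. Thus $f_e'\asymp p_e$ everywhere. The \emph{boundary data} of a solution are its initial $v$ and its final $h$.

For two solutions let $\eta$ be the difference of the energies and $\theta$ the difference of the velocities, with corresponding free flights extrapolated to equal times. Then $\theta$ is a history along the reference, and $\sum\eta_k=0$. Put
\[ Q=\la\eta,\theta\ra . \]

\begin{lem}\label{hyp}
The modified equations have exactly one solution for any boundary data. For two solutions, $Q$ increases at each event by an amount $\asymp p_e\pi_e^2$, and on every window $I$
\begin{equation}\label{window}
|\eta|^2+N^2+|Q|\lesssim D(I).
\end{equation}
There is a constant $\vartheta<1$ such that a window at distance at least $lT$ from the ends carries at most a fraction $C\vartheta^{2l}$ of the total dissipation. An end at which $Q=0$ may be ignored in measuring this distance.
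\end{lem}

\begin{proof}
For given initial $v$, all later velocities are affine functions of the collision speeds. Let $F_e'=f_e$. The equations say that the collision speeds form a critical point of
\begin{equation}\label{action}
\sum_ec_eF_e(p_e')-\la h_{\rm fin},v_{\rm fin}\ra ,
\end{equation}
where $p'_e$ are the unknown speeds. This function is strongly convex, so it has exactly one critical point.

For two solutions with speeds $p',p''$ the increment of $Q$ is $c_e(f_e(p')-f_e(p''))(p'-p'')\asymp p_e\pi_e^2$. At a collision of $k$ we have $|\eta_k|\lesssim p_e|\pi_e|$, and at a crossing $\eta$ changes by $O(p_e|\pi_e|)$. Every ball collides in $I$, so $|\eta|\lesssim\sqrt{D(I)}$. At a strong collision $|\theta|_0\lesssim\sqrt{D(I)}$ by Lemma \ref{observe}, \eqref{Nbounds} and \eqref{lower}. So $|Q|\lesssim D(I)$ there, and hence on all of $I$.

Let $\Sigma_l$ be the increment of $Q$ over the $2l+1$ windows centred at a given one. Applying \eqref{window} to the two outer windows gives $\Sigma_l\lesssim\Sigma_l-\Sigma_{l-1}$. So $\Sigma_l$ grows geometrically. If $Q=0$ at one end, the same argument applies to the increments measured from that end.
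\end{proof}

Linearizing, we obtain the same estimates for tangent vectors.

A collision of ball $k$ is a \emph{$\delta$-corner} if $s\,d_j\le\delta$ for some $j\ne k$. We use two conditions on a window, at \emph{level} $\delta$:
\begin{enumerate}
\item[(R1)] $\sum p_e^{-3}\le\delta^{-1.9}$, the sum being over the events of the window;
\item[(R2)] no collision in the window is a $\delta$-corner.
\end{enumerate}
By the flux bound, $\sum p_e^{-1.8}$ is integrable, and it dominates $(\sum p_e^{-3})^{0.6}$. The flux of $\delta$-corners is $\lesssim\int s\cdot(\delta/s)\,ds$. Hence, for a given window,
\begin{equation}\label{flux}
\nu(\text{(R1) fails})\lesssim\delta^{1.14},\qquad\nu(\text{(R2) fails})\lesssim\delta .
\end{equation}

\begin{lem}\label{perturb}
Let $\delta$ be small and let the reference satisfy (R1) on a window. Suppose that the difference between a solution and the reference satisfies $\sqrt D+|\eta|+N\le\eps\le\delta$ there. Then
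\begin{equation}\label{relative}
\sum|p_e'/p_e-1|\lesssim\delta^{1/20},
\end{equation}
so on this window the solution is a formal orbit. At a collision of speed $s$ its heights differ from those of the reference by $O(\eps/s)$.
\end{lem}

\begin{proof}
The left side of \eqref{relative} is $\lesssim D^{1/2}(\sum p_e^{-3})^{1/2}$. At a collision, \eqref{Nbounds} and \eqref{lower} give $|\theta|_0\lesssim\eps/s$, and $|s'-s|\lesssim\eps/\sqrt s$. So all relative velocities change by $O(\eps/s)$, and we conclude by \eqref{energy}.
\end{proof}

We also need Liouville measure in terms of the boundary data. Write the equations of the collisions as $\beta(\gamma s^2-h_k)=0$. If $h_k$ is expressed through the initial energies, the derivative with respect to the collision speeds is triangular, with diagonal entries $2c_ep_e$. If $h_k$ is expressed through the final energies, it is the Hessian $\mathcal H$ of \eqref{action}. For fixed speeds the initial and final energies differ by a translation. Therefore
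\begin{equation}\label{density}
dh\,dv=\rho\,dh_{\rm fin}\,dv_{\rm in},\qquad\rho=\frac{\prod_{\rm collisions}2c_ep_e}{\det\mathcal H},\qquad\mathcal H=\sum_e2c_ep_e\,(dp_e)^2 ,
\end{equation}
where $p_e$ now denotes the speeds of the formal orbit in question. The linear forms $dp_e$ depend only on the list. So $\mathcal H$ is a sum of nonnegative forms of rank one with weights $p_e$, and for two formal orbits
\begin{equation}\label{distortion}
|\log(\rho'/\rho)|\le2\sum|\log(p'_e/p_e)| .
\end{equation}

\subsection{The splice of two points}

We say that $z$ \emph{follows} $x$ in the future if the two orbits have the same sequence of collisions and if, on the window $I_i$, $i\ge0$, their corresponding energies, velocities and collision times differ by $O(\vartheta^{|i|/20})$. Following in the past is defined in the same way.

\begin{lem}\label{splice}
Let $r$ be small, $\delta\le r^2$ and $\eps\le r\delta$. Let $x,y$ lie in the same chamber, have gaps at least $r$, and satisfy $|h_x-h_y|+|v_x-v_y|_0\le\eps$. Assume (R1) on $I_i$ at level $\delta\vartheta^{|i|}$, for $x$ if $i<0$ and for $y$ if $i\ge0$.
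\begin{enumerate}
\item[(a)] There is a formal orbit $z=[x,y]$ with the past list of $x$ and the future list of $y$. On $I_i$ its difference from $x$, respectively $y$, satisfies
\[ \sqrt D+|\eta|+N\lesssim\eps r^{-1/2}\vartheta^{|i|}. \]
We have $|z-x|\lesssim\eps/r$, and $z$ follows $x$ in the past. For a \emph{lag} $\tau$ with $|\tau|\lesssim|v_x-v_y|+\eps/r$, the shifted orbit $\Phi^\tau z$ follows $y$ in the future.
\item[(b)] At every collision in $I_i$ that is not a $\delta\vartheta^{|i|}$-corner of the reference, the other heights of $z$ are positive. We call the splice \emph{valid} if there are only finitely many such corners and the heights are positive at these as well. A valid splice is a true orbit.
\item[(c)] If the pair $(x,y)$ is random with density at most $A$ with respect to $\nu\times\nu$, then the valid splices have density $\lesssim Ar^{-C}$ with respect to $\nu$.
\end{enumerate}
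\end{lem}

\begin{proof}
Keep $M$ collisions on each side. Solve the modified equations for the joined list, with the initial $v$ of $x$ and the final $h$ of $y$, and call the solution $z_M$. Let $(\eta^-,\theta^-)$ and $(\eta^+,\theta^+)$ be its differences from $x$ and from $y$. The forms $Q^\pm$ vanish at the outer ends. So the total dissipation satisfies, at time $0$,
\begin{equation}\label{cost}
D\asymp Q^--Q^+=\la\eta^-,v_y-v_x\ra+\la h_y-h_x,\theta^+\ra .
\end{equation}
Since $h_k\gtrsim r$, \eqref{window} and \eqref{Nbounds} bound the right side by $C\eps\sqrt{D/r}$. So $\sqrt D\lesssim\eps r^{-1/2}$, and Lemma \ref{hyp} gives the decay in $|i|$. Lemma \ref{observe}(a) bounds $\bar\theta$, and hence $|z_M-x|$ and the lag. Applied to $z_M-z_{M'}$, the same two lemmas show that $z_M$ converges as $M\to\infty$. The remaining claims of (a) and (b) follow from Lemma \ref{perturb}.

For (c) it suffices to bound the density of $z_M$ uniformly in $M$. Outside a set whose probability tends to zero, $z_M$ is a true orbit whenever $z$ is valid, and it ends in the same chamber as $y$. Fix the sequences of colliding balls. Split the collision speeds into past and future ones, and take the Schur complement in $\mathcal H$. This gives
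\begin{equation}\label{factor}
\rho=\rho^-\rho^+/J,\qquad J=\det(1+RS).
\end{equation}
Here $\rho^\pm$ are the densities \eqref{density} of the two halves. The matrices $R,S\ge0$ are defined at time $0$. We have $\theta=R\eta$ for tangent vectors with initial $\theta=0$, and $\eta=-S\theta$ for those with final $\eta=0$. Equivalently,
\begin{equation}\label{Smin}
\la S\theta,\theta\ra=\min\sum_{\text{future }e}2c_ep_e\,(dp_e)^2 ,
\end{equation}
the minimum being over the histories that start from $\theta$. By \eqref{window}, $|S\theta|\lesssim|\theta|_0$, and $|R\eta|_0\lesssim|\eta|/r$ when $\sum\eta_k=0$. So $1\le J\lesssim r^{-C}$.

The points $x$, $y$ and $z_M$ have coordinates $(v_{\rm in},h_x)$, $(v_y,h_{\rm fin})$ and $(v_{\rm in},h_{\rm fin})$. Their densities in these coordinates are $\rho^-(x)$, $\rho^+(y)$ and $\rho(z_M)$. The point $z_M$ determines both sequences of colliding balls, so the map $(x,y)\mapsto(z_M,h_x,v_y)$ is injective. By \eqref{relative} and \eqref{distortion}, $d\nu(x)\,d\nu(y)\asymp J\,d\nu(z_M)\,dh_x\,dv_y$. Integrating over $h_x$ and $v_y$ proves (c).
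\end{proof}

\section{Orbits with two corners}\label{s:corners}

\begin{prop}\label{double}
There is $c>0$ such that the points whose orbit has two $\delta$-corners in $[0,\delta^{-c}]$, more than $\sqrt\delta$ apart in time, have measure $O(\delta^{1+c})$.
\end{prop}

\subsection{Tame corners}

Let $r=\delta^\eps$ with $\eps$ small, and consider a $\delta$-corner of the balls $k$ and $j$. Neglect gravity and the height $d_j$ for a moment. Each of the two balls then collides at most once, since a collision of one increases the relative velocity $u$ of the other. Consider this passage of the particles $0,k,j$, and also the passages with the same incoming or the same outgoing velocities. The relative velocities in all of them belong to a finite set of nonzero linear forms in $(s,u_j)$.

The corner is \emph{$r$-tame} if these forms are at least $r$ in absolute value, and the other balls are at distance at least $r$ from the floor and from each other. By the flux bound,
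\begin{equation}\label{untame}
\nu(\text{a given window has a $\delta$-corner that is not $r$-tame})\lesssim\delta r .
\end{equation}
The \emph{passage} through a tame corner takes time $O(\delta r^{-3})$ and contains at most two collisions. There is no other collision within time $cr$. An \emph{exit} is a state at a time between $r^3$ and $2r^3$ after the corner, and an \emph{entry} is defined symmetrically. These states have gaps $\gtrsim r^4$ and energies $h_i\gtrsim r^2$.

At an exit, name the two balls so that $k\prec j$. Then $w=v_j-v_k\gtrsim r$. With $s=(2h_k/\mu_0\mu_k)^{1/2}$ put
\[ G=\frac{h_j}{\mu_j}-\frac{\mu_0}2(w+s)^2-\frac{\mu_k}2w^2 . \]
This is the height of $j$ at the moment when $k$ leaves the floor, if the free flight is extrapolated backwards.

The quantity $\Lambda=u_kd_j-u_jd_k$ equals $sG$ at that moment. At a collision of either ball it changes sign, and it equals plus or minus the speed times the height of the other ball. In free flight $\dot\Lambda=(d_k-d_j)/\mu_0$, so over the passage $|\Lambda|$ drifts by $O(r^{-C}\Lambda^2)$. We draw two conclusions. First, $|G|\lesssim\delta/r$ at the exit of a tame $\delta$-corner. Second, for nearby formal orbits with a given list, \emph{the sign of $G$ decides whether the heights at the collisions of the passage are positive}.

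Let $e_i$ be the coordinate vectors. Differentiating, we find $dG=\la A,dh\ra-\la B,dv\ra$, where
\[ A=\frac{e_j}{\mu_j}-\frac{w+s}{\mu_ks}\,e_k,\qquad B=\bigl(\mu_0(w+s)+\mu_kw\bigr)(e_j-e_k). \]
The second derivatives of $G$ are $O(r^{-C})$. Proper alignment takes the form
\begin{equation}\label{align}
q=\la A,B\ra\gtrsim r .
\end{equation}
By time reversal there is a corresponding function $G'$ at an entry, with $dG'=\la A',dh\ra+\la B',dv\ra$ and $q'=\la A',B'\ra\gtrsim r$.

\subsection{Thickening a pair of corners}

\begin{lem}\label{thick}
Let $r=\delta^\eps$ with $\eps$ small, and let $\delta\le\varrho\le\sqrt\delta$. Let $\mathcal B$ be a set of points whose orbits satisfy (R1) at level $\varrho$ on the windows meeting $[0,1/r]$, and have two $r$-tame $\delta$-corners in $[0,1/r]$ that lie in different passages.
\begin{enumerate}
\item[(a)] If at most $m$ collisions between the passages are $\varrho$-corners, then $\nu(\mathcal B)\lesssim r^{-C}n^m\delta^2/\varrho$.
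\item[(b)] If no collision between the passages is a $\varrho\vartheta^l$-corner, where $lT$ is its distance in time from the nearer passage, then $\nu(\mathcal B)\lesssim r^{-C}\delta^2/\varrho$.
\end{enumerate}
\end{lem}

\begin{proof}
By invariance, at the cost of a factor $r^{-C}$, we may assume that time $0$ is an exit of the first passage and that a fixed time $\ell\le1/r$ is an entry of the second. We also fix the chambers at these times. For each sequence of colliding balls, tile the space of boundary data on $[0,\ell]$ by cubes of side $r^{C_1}\varrho$, with $C_1$ large. Keep the cubes that contain the data of a point of $\mathcal B$, and use such a point as the reference for its cube.

Take two solutions whose data differ by $\xi$. Then $D\asymp Q(\ell)-Q(0)\lesssim|\xi|\,(|\theta(\ell)|_0+|\eta(0)|)$. By Lemma \ref{observe}(a) and \eqref{cross}, $N+|\eta|\lesssim|\xi|+\sqrt{D/r}$ on $[0,\ell]$. Also $|\theta(\ell)|_0\lesssim N/r$. Hence
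\begin{equation}\label{lip}
\sqrt D+|\eta|+N\lesssim r^{-C}|\xi| .
\end{equation}
By Lemma \ref{perturb} and \eqref{distortion}, all data in a cube give formal orbits, with comparable densities $\rho$. Their collision times differ from those of the reference by $o(r^3)$. Their initial states satisfy $|G|\lesssim\varrho/r$, a condition of Lebesgue measure $\lesssim r^{-C}\varrho$.

\emph{The set $\mathcal B$ occupies a fraction $\lesssim r^{-C}(\delta/\varrho)^2$ of each cube.} Evaluate $A,B,A',B'$ at the reference. Take two points of the cube whose initial velocities differ by $tA$ and whose final energies differ by $t'B'$. Up to errors $O(r^{-C}\varrho(|t|+|t'|))$,
\[ \Delta G=\la A,\eta(0)\ra-tq,\qquad\Delta G'=t'q'+\la B',\theta(\ell)\ra . \]
On the other hand $0\le Q(\ell)-Q(0)=t'\la B',\theta(\ell)\ra-t\la A,\eta(0)\ra$. With \eqref{align} this gives
\[ t'\Delta G'-t\Delta G\gtrsim r\,(t^2+t'^2). \]
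On $\mathcal B$ we have $|G|+|G'|\lesssim\delta/r$. So $\mathcal B$ meets each plane of this family in a set of diameter $\lesssim r^{-C}\delta$, and the claim follows from Fubini's theorem.

It remains to bound the number of these formal orbits with a given initial state. In case (b), the decay in Lemma \ref{hyp} and Lemma \ref{perturb} show that they are all true orbits, so there is at most one.

In case (a) we reconstruct the sequence of collisions step by step. Call a ball a \emph{candidate} if, when the current free flight is extrapolated to its landing, its speed $s$ and all the other heights satisfy $s\,d_j>-\varrho/4$. By Lemma \ref{perturb} the next ball $k$ of the list is always a candidate. If its collision is not a $\varrho$-corner of the reference, then even $s\,d_j>\varrho/3$ for all $j\ne k$. Any other ball $j$ then lands later by some time $\sigma$, with a speed $s'$ such that $s'\sigma\ge d_j$. The extrapolated height of $k$ at that moment is at most $-s\sigma$, and $s's\sigma\ge s\,d_j>\varrho/3$. So $k$ is the only candidate. There is thus a choice at no more than $m$ steps, and there are at most $n^m$ formal orbits.

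Multiplying the fraction, the multiplicity and the measure of the initial states proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{double}}

We use induction on $n$, for all masses at once. For $n=1$ there are no corners. By a \emph{pair} we mean two $\delta$-corners more than $\sqrt\delta$ apart.

\emph{Step 1: pairs in a bounded time interval, with no strong collision strictly between them, have measure $O(\delta^{1+c})$.}

Let $r=\delta^\eps$ with $\eps$ small. By \eqref{untame} we may assume that both corners are $r$-tame, so their passages are at least $cr$ apart. By Lemma \ref{basic}(c) some ball $l$ does not collide between the passages. At the cost of a factor $r^{-C}$ we fix $l$ and assume that time $0$ lies between them.

Remove $l$ at time $0$ and let the rest, $Y$, evolve by itself in both directions of time. After normalizing the masses, $Y$ is a system of $n-1$ balls. Let $l$ move freely. Volume is the product of the volume for $Y$ and of Lebesgue measure for the position and velocity of $l$.

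A passage that does not involve $l$ is a $2\delta$-corner of $Y$. A passage that involves $l$ implies that $|d_l|\lesssim r^{-C}\delta$ at one of the $O(1/r)$ collisions of $Y$ with speed $\gtrsim r$. There are three cases.
\begin{enumerate}
\item Neither passage involves $l$. Then $Y$ has energy $\gtrsim r^2$. After scaling it to energy $1$, it has two $O(r^{-3}\delta)$-corners within time $O(1/r)$, at least $cr$ apart. By induction the measure is $\lesssim(r^{-3}\delta)^{1+c}$.
\item Exactly one involves $l$. By \eqref{flux} and scaling, $Y$ lies in a set of volume $\lesssim r^{-C}\delta$. Given $Y$ and the velocity of $l$, the position of $l$ lies in a set of length $\lesssim r^{-C}\delta$.
\item Both involve $l$. Given $Y$, the position of $l$ is prescribed up to $r^{-C}\delta$ at two times at least $cr$ apart, in $O(r^{-2})$ ways. This has measure $\lesssim r^{-C}\delta^2$.
\end{enumerate}
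For small $\eps$ all three bounds are $O(\delta^{1+c})$.

\emph{Step 2: for some $\eps_1>0$, pairs in $[0,\eps_1\log(1/\delta)]$ have measure $O(\delta^{1+c})$.}

Put $r=\delta^{\eps_1}$, $\varrho=\delta^{1-\eps_2}$ and $K=\eps_1\log(1/\delta)$, with $\eps_1\ll\eps_2\ll1$. Fix a small $\eps$ that does not depend on $\eps_2$. On the windows meeting $[0,K]$ we discard
\begin{itemize}
\item the $\delta$-corners that are not $r$-tame,
\item the $\varrho$-corners that are not $\varrho^\eps$-tame,
\item the failures of (R1) at level $\varrho$,
\item the pairs of Step 1 at level $\varrho$.
\end{itemize}
This costs $\lesssim K(\delta r+\varrho^{1+c})$, which is $O(\delta^{1+c})$ with a smaller $c$. On the remaining orbits, the $\varrho$-corners between consecutive strong collisions belong to a single passage. There are $O(K)$ strong collisions by Lemma \ref{basic}(b). So Lemma \ref{thick}(a) applies with $m=CK$ and gives the bound $\delta^{1+\eps_2-C\eps_1}$.

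\emph{Step 3: all pairs.}

Now put $r=\delta^{\eps_3}$ and $\varrho=\delta^{1-\eps_4}$, where $\eps_3\ll\eps_4$ and $\eps_4$ is small in terms of the exponents of Step 2. Let $K=\eps_1\log(1/\varrho)/(2T)$. On the windows meeting $[0,1/r]$ we discard
\begin{itemize}
\item the $\delta$-corners that are not $r$-tame,
\item the failures of (R1) at level $\varrho$,
\item all $\varrho\vartheta^K$-corners,
\item the pairs of $\varrho$-corners at most $KT$ apart.
\end{itemize}
By Step 2 and \eqref{flux} this costs $\lesssim\varrho^{1+c}/r$, apart from the first item. We consider only pairs in $[0,r^{-1/2}]$, and need the first item only there, where it costs $O(\delta\sqrt r)$. The remaining orbits satisfy the hypothesis of Lemma \ref{thick}(b), which gives the bound $\delta^{1+\eps_4-C\eps_3}$. \qed

\section{Proof of Theorem \ref{main}}\label{s:proof}

By approximation on each chamber it is enough to treat $\alpha=1$. Assume $\|f\|_1,\|g\|_1\le1$ and $\int g\,d\nu=0$.

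\subsection{Coarse graining}

Let $L$ be large. In this subsection $\delta=e^{-c_1L}$ with $c_1$ small, $\tau_0=\delta^{1/100}$ and $r=\sqrt{\tau_0}$. Two points belong to the same element of the partition $\mathcal P$ if
\begin{itemize}
\item they lie in the same chamber,
\item they have the same sequences of colliding balls on $[-L,0]$ and on $[0,L]$,
\item they have the same value of $\lfloor v_1/\tau_0\rfloor$.
\end{itemize}
Let $\Pi$ be the conditional expectation with respect to $\mathcal P$. \emph{Negligible} will mean $O(e^{-cL})$.

Let $\mathcal E$ be the set of points that have a gap below $r$, or a collision within time $r$ of $\pm L$, or $v_1$ within $\tau_0^2$ of $\tau_0\mathbb Z$. Its measure is negligible. If $c_1$ is small, then
\begin{equation}\label{stable}
\begin{minipage}{0.85\textwidth}
whenever $z$ follows $x$ in the future, $t\ge2L$ and $\Phi^tx\notin\mathcal E$, the points $\Phi^tz$ and $\Phi^tx$ lie in the same element of $\mathcal P$.
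\end{minipage}
\end{equation}
The same holds in the past for $t\le-2L$.

\begin{lem}\label{markov}
Let $g_*$ be either $g$ or a $\mathcal P$-measurable function bounded by $1$, and put $\psi=g_*\circ\Phi^{-4L}$. Then $\int(\psi-\Pi\psi)\,f\circ\Phi^t\,d\nu$ is negligible, uniformly in $t\ge L$.
\end{lem}

\begin{proof}
Let $x,y$ have law $\nu$ and be conditionally independent points of the same element of $\mathcal P$. Then $\int\Pi\psi\cdot f\circ\Phi^t\,d\nu=\E\,\psi(x)f(\Phi^ty)$.

We first show that $x$ and $y$ are close. On $[-L+T,L-T]$ the orbit of $y$ is a formal orbit for the list of $x$. The increments of $Q$ are $c_e(p_e+p_e')(p_e-p'_e)^2$, and their sum is bounded because $Q$ is. The proof of \eqref{window}, with the increment of $Q$ in place of $D$, works in each window where $\sum p'_e\lesssim1$. Since the total of the $p_e'$ is $O(L)$, these include half of the windows in $[L/2,L-T]$ and half of those in $[-L+T,-L/2]$. As in Lemma \ref{hyp}, the dissipation on $[-L/2,L/2]$ is therefore $O(e^{-c_2L})$, with $c_2$ independent of $c_1$.

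Outside a negligible set, $x$ and $y$ avoid $\mathcal E$, satisfy (R1) and (R2) at level $\delta\vartheta^{|i|}$ on every $I_i$, and satisfy (R1) at level $\delta$ on $[-L,L]$. For small $c_1$, Lemma \ref{splice} then gives valid splices $z=[x,y]$ and $z'=[y,x]$ with lags $O(\tau_0)$. Both lie in the same element of $\mathcal P$ as $x$ and $y$.

For the truncated splices, the map $(x,y)\mapsto(z_M,z_M')$ exchanges the future sequences of collisions and the data $h_{\rm fin}$. So it is injective. By \eqref{factor} and \eqref{distortion} its Jacobian is $J(x)J(y)/J(z_M)J(z_M')$, up to a negligible relative error. By \eqref{relative}, and with negligible relative errors as quadratic forms, $R(z_M)$ equals $R(x)$ and $S(z_M)$ equals $S(y)$. The same holds for $z_M'$ with $x$ and $y$ exchanged.

We claim that $S(y)$ equals $S(x)$ in the same sense. Let $S'\le S$ be defined by \eqref{Smin} with a time horizon of at least $L/4$. Let $(\eta,\theta)$ and $(\eta',\theta')$ be the two minimizing tangent vectors with the same $\theta(0)$. The expression $\la\eta',\theta\ra-\la\eta,\theta'\ra$ is conserved, and at time $0$ it equals $\la(S-S')\theta,\theta\ra$. Evaluating it at a strong collision near time $L/8$, Lemma \ref{hyp} shows that it is a negligible multiple of $\la S\theta,\theta\ra$. So the horizon may be shortened. The events of either point up to time $L/4$ are events of the other, and their speeds have ratio negligibly close to $1$. This proves the claim.

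Thus the Jacobian is negligibly close to $1$. The density of $(x,y)$ depends only on the element of $\mathcal P$. Hence the law of $z_M$, and in the limit that of $z$, is negligibly close to $\nu$ in total variation. Finally, outside a negligible set, $\psi(z)-\psi(x)$ is negligible by \eqref{stable} or by the Lipschitz property of $g$. So is $f(\Phi^tz)-f(\Phi^ty)$, provided that $\Phi^ty$ has gaps at least $r$. Therefore $\E\,\psi(x)f(\Phi^ty)$ is negligibly close to $\int\psi\cdot f\circ\Phi^t\,d\nu$.
\end{proof}

Given a large $t$, take $L=C\log t$, so that negligible quantities are $O(t^{-2})$. Put $g_0=g$ and $g_{k+1}=\Pi(g_k\circ\Phi^{-4L})$. Since $\Pi$ is an orthogonal projection, $\sum_k\|g_{k+1}-g_k\circ\Phi^{-4L}\|_{L^2}^2\le1$. So there is $1\le k\le t/(8L)$ for which
\[ \varphi_-=g_k\circ\Phi^{-2L}\quad\text{and}\quad\varphi_+=g_{k+1}\circ\Phi^{2L}\quad\text{satisfy}\quad\|\varphi_--\varphi_+\|_{L^2}\le t^{-1/3}. \]
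By Lemma \ref{markov}, the correlation at time $t$ equals $\int\varphi_-\cdot f\circ\Phi^{t'}d\nu+O(1/t)$ for some $t'$.

Let $\varphi$ be the average of $\varphi_-$ along the flow with a smooth kernel of width $\sigma$, to be chosen below. Then $\int\varphi\,d\nu=0$, $|\varphi|\le1$, and the derivatives along the flow satisfy $|\dot\varphi|+|\ddot\varphi|\lesssim\sigma^{-2}$. As $\|f\circ\Phi^u-f\|_{L^1}\lesssim|u|$,
\begin{equation}\label{reduction}
\Bigl|\int g\cdot f\circ\Phi^t\,d\nu\Bigr|\lesssim t^{-1}+\sigma+\|\varphi\|_{L^1}.
\end{equation}

Let $x,z$ be random points, each of density at most $A\ge1$. Suppose that $\Phi^\tau z$ follows $x$ in the past or in the future, for some random $|\tau|\le1$. We apply \eqref{stable} to $\varphi_-$ in the first case and to $\varphi_+$ in the second, and integrate over the time shifts. This gives
\begin{equation}\label{saturated}
\E\sup_{|u|\le1}\bigl|\varphi(\Phi^{u+\tau}z)-\varphi(\Phi^ux)\bigr|\lesssim A\sigma^{-1}t^{-1/3}.
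\end{equation}
The same bound holds on any event on which the hypotheses are satisfied.

\subsection{The flow direction}

\begin{lem}\label{flow}
There is $c_3>0$ such that $\|\dot\varphi\|_{L^1}\lesssim\sigma^{-2}t^{-c_3}$.
\end{lem}

\begin{proof}
For $x=(h,v)$ and $x'=(h',v')$ put $\omega(x,x')=\la h,v'\ra-\la h',v\ra$ and
\[ \mathcal A(x,x')=\tfrac32\,\omega(x,x')+\tfrac12\bigl(\la h',v'\ra-\la h,v\ra\bigr). \]
This is the integral of $2\la h,dv\ra-\la v,dh\ra$ along the segment from $x$ to $x'$. For two formal orbits with the same list, $\mathcal A$ is constant in free flight. By \eqref{cross} and \eqref{coll} it changes by $\frac12c_e(p_e'-p_e)^3$ at an event. If $h'=h$ and $v'=v+\tau(1,\dots,1)$, then $\mathcal A=2\tau$.

Let $\delta$ be small and $r=\delta^{1/100}$. Choose $x$ with law $\nu$, and choose $y$ uniformly within distance $\delta^2$ of $(h_x,v_x+\delta e_1)$. Outside a set of probability $O(r)$, Lemma \ref{splice} applies at level $2\delta/r$. It gives valid splices $z=[x,y]$ and $z'=[y,x]$, with lags $\tau$ and $\tau'$. By (R1), the cubic increments along either splice add up to $O(\delta^{2.05}/r)$. Within this error, $\mathcal A(x,z)$ and $\mathcal A(y,z')$ vanish, $\mathcal A(y,z)=2\tau$ and $\mathcal A(x,z')=2\tau'$. Adding around the loop $x,z,y,z'$ gives
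\[ -2(\tau+\tau')=\tfrac32\,\omega(x-y,z-z')+O(\delta^{2.05}/r). \]
Up to $O(\delta^3/r)$ we have $\omega(x-y,z-z')=\la h_z-h_{z'},\delta e_1\ra$. To the same accuracy this is the sum of the quantities \eqref{cost} for the two splices. Each of them is $\gtrsim r\delta^2$, because $\delta\lesssim|\theta^--\theta^+|_0\lesssim\sqrt{D/r}$. Hence
\[ r\delta^2\lesssim|\tau+\tau'|\lesssim\delta^2/r . \]
All four points have densities $\lesssim\delta^{-C}$. Four applications of \eqref{saturated} show that, off the exceptional set, $|\varphi(\Phi^{\tau+\tau'}x)-\varphi(x)|$ has mean $\lesssim\delta^{-C}\sigma^{-1}t^{-1/3}$. Taylor's formula now gives $\|\dot\varphi\|_{L^1}\lesssim\sigma^{-2}(r+\delta^{-C}t^{-1/3})$. We take $\delta$ to be a small negative power of $t$.
\end{proof}

Choose $\sigma=t^{-c_3/4}$ and put $\zeta=t^{-c_3/2}$, where we may assume $c_3\le1/3$. Then $\sup_{|u|\le1}|\varphi\circ\Phi^u-\varphi|$ has mean $O(\zeta)$. So the lag no longer matters, and in the situation of \eqref{saturated}
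\begin{equation}\label{hopfstep}
\E|\varphi(z)-\varphi(x)|\lesssim A\zeta .
\end{equation}

\subsection{The Hopf argument}

Let $\delta$ be small, let $\eps_1\ll\eps_2\ll1$, and put
\[ r=\delta^{\eps_1},\qquad r_0=\sqrt r,\qquad\delta'=\delta/r_0,\qquad\varrho_1=\delta^{1-\eps_2},\qquad\varrho=\delta^{1-2\eps_2}. \]
Let $K$ be the least integer with $\vartheta^K\le\delta$. Give the window $I_i$ the level $\varrho\,\vartheta^{\max(|i|-K,0)}$. A point is \emph{simple} if, at these levels, it satisfies (R1) on every window and all its corners lie in a time interval of length $\sqrt\varrho$. Using Proposition \ref{double} for $|i|\le2K$ and \eqref{flux} for the rest,
\begin{equation}\label{simple}
\nu(\text{not simple})\lesssim\varrho^{1+c},
\end{equation}
with $c$ independent of $\eps_1,\eps_2$.

A $\delta'\vartheta^{|i|}$-corner in $I_i$ is called \emph{dangerous}. A simple point is \emph{good} if its dangerous corners have $|i|<K$ and are $r$-tame. By \eqref{flux}, \eqref{untame} and \eqref{simple}, the points that are not good have measure $O(\delta^{1+c})$.

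\begin{prop}\label{step}
Let $x,y$ be random points in the same chamber, with gaps at least $r_0$ and with $|h_x-h_y|+2|v_x-v_y|\le\delta$. Suppose that each has density $O(1)$ and that the pair has density $O(\delta^{-C})$. Then $\E|\varphi(x)-\varphi(y)|\lesssim\delta^{1+c}+\delta^{-C}\zeta$.
\end{prop}

\begin{proof}
We may assume that both points are good. If neither the past of $x$ nor the future of $y$ has a dangerous corner, then $[x,y]$ is valid, and we conclude by Lemma \ref{splice}(c) and \eqref{hopfstep}. The same applies with $x$ and $y$ exchanged. A good point has dangerous corners on at most one side of time $0$. So in the remaining cases both points have one in the past, or both have one in the future. Time reversal preserves $h$ and $\nu$, and \eqref{hopfstep} is symmetric, so it suffices to treat the first case.

The future of $y$ then has no corners at the levels used to define simple points. The only such corners of $x$ form one tame passage. We shall find a past that can be joined to the futures of both $x$ and $y$.

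Let $x'=\Phi^{-t_0}x$ be an exit of this passage, with $t_0\in r^3\mathbb N$. Let $G,A,B,q$ be as in \eqref{align} at $x'$. Put $\varrho_2=r^{C_2}\varrho_1$ with $C_2$ large, and choose $\hat x$ uniformly within distance $\varrho_2$ of
\[ (h_{x'}-\varrho_1B,\ v_{x'}+\varrho_1A). \]
The point $x'$ has density $\lesssim Kr^{-3}$ and $|\hat x-x'|\lesssim\varrho_1/r$. So $\hat x$ has density $\lesssim r^{-C}$, and by \eqref{simple} it is simple outside a set of probability $O(\delta^{1+c})$. Also $G(\hat x)=-(2+o(1))q\varrho_1$. Thus $\hat x$ has just passed a $\varrho$-corner, and this passage contains all its corners.

Use Lemma \ref{splice} at level $c\varrho$ to form
\[ z_1=\Phi^{t_0}[\hat x,x'],\qquad z_2=[z_1,y]. \]
The perturbations are $O(r^{-C}\varrho_1)$, much smaller than $\varrho$. So the heights are positive at all collisions outside the passage. Once $z_1$ is known to be valid, Lemma \ref{perturb} shows that it inherits (R1), and (R2) outside the passage, so that $z_2$ is defined. Both splices use the passage of the true orbit $\hat x$, for which $G<0$. It is therefore enough to show that $G<0$ at the exits of $z_1$ and $z_2$.

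Let $z$ be one of them. Put $z_0=x$ if $z=z_1$, and let $z_0$ be the formal orbit $[x,y]$ if $z=z_2$. We compare states at the exit, modulo the flow direction. In both cases $z_0-x'=O(r^{-C}\delta)$. After the exit, $z$ and $z_0$ have the same list and are asymptotic, so $Q(z-z_0)\le0$. Before the exit, $z$ and $\hat x$ have the same list and are asymptotic, so $Q(z-\hat x)\ge0$. Write $z-z_0=(\eta,\theta)$. Up to an error $O(r^{-C}\varrho_1\varrho_2)$, with $C$ independent of $C_2$,
\[ Q(z-\hat x)=\la\eta+\varrho_1B,\theta-\varrho_1A\ra=Q(z-z_0)-\varrho_1\,dG(\eta,\theta)-q\varrho_1^2 . \]
For large $C_2$ it follows that $dG(\eta,\theta)\le-q\varrho_1/2$. Since $|G(z_0)|\lesssim r^{-C}\delta$, we get $G(z)<0$. Both splices are valid.

The triple $(x,y,\hat x)$ has density $O(\delta^{-C})$. We apply Lemma \ref{splice}(c) first with $y$ fixed and then to the pair $(z_1,y)$. It shows that $z_1$ and $z_2$ have densities $O(\delta^{-C})$. Up to lags, $z_1$ follows $x$ in the future, $z_2$ follows $z_1$ in the past, and $z_2$ follows $y$ in the future. Three applications of \eqref{hopfstep} finish the proof.
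\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Parametrize a chamber by $v$ and the heights of the $n-1$ lower balls. In these coordinates $\nu$ is a multiple of Lebesgue measure, and the height of the top ball is a concave function. So the part $\Omega$ of the chamber where all gaps are at least $r_0$ is convex. Its complement has measure $O(r_0)$.

Take independent uniform points $X,Y\in\Omega$ and divide the segment between them into $\lceil C/\delta\rceil$ equal steps. Each division point has bounded density, and each pair of consecutive points has density $O(\delta^{-C})$. By Proposition \ref{step},
\[ \E|\varphi(X)-\varphi(Y)|\lesssim\delta^c+\delta^{-C}\zeta . \]
Take $\delta$ to be a small power of $\zeta$. Then on each chamber $\varphi$ is within $O(t^{-c})$ of a constant in $L^1$. For two adjacent chambers, some fixed $\Phi^u$ with $|u|\le1$ maps a set of positive measure from one into the other. As $\|\dot\varphi\|_{L^1}\lesssim\zeta$, the constants agree up to $O(t^{-c})$. Since $\varphi$ has mean zero, $\|\varphi\|_{L^1}\lesssim t^{-c}$. The theorem now follows from \eqref{reduction}.
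\end{proof}

\section{Extension of results}\label{s:ext}

The observable $f$ entered the proof in only two places: at the end of Lemma \ref{markov}, and through the bound $\|f\circ\Phi^u-f\|_{L^1}\lesssim|u|$. Both arguments apply to a product $\prod_{i=1}^kf_i\circ\Phi^{t_i}$ with $t_i\ge0$, with errors multiplied by $k$. Splitting off one factor at a time, we obtain mixing of all orders at a polynomial rate.

\begin{cor}
For the systems of Theorems \ref{main} and \ref{stacked}, and for times $t_0<\dots<t_k$ with $t_{i+1}-t_i\ge t\ge1$,
\[ \Bigl|\int\prod_{i=0}^kf_i\circ\Phi^{t_i}\,d\nu-\prod_{i=0}^k\int f_i\,d\nu\Bigr|\le C_k\,t^{-a\alpha}\prod_{i=0}^k\|f_i\|_\alpha . \]
\end{cor}

There is also a rate in the ergodic theorem.

\begin{cor}
For the same systems and every H\"older function $f$ there is $a'>0$ such that, for almost every $x$,
\[ \frac1t\int_0^tf(\Phi^ux)\,du=\int f\,d\nu+O_x(t^{-a'}). \]
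\end{cor}

\begin{proof}
By Theorem \ref{main} the time average has variance $O(t^{-c})$. Apply Chebyshev's inequality and the Borel--Cantelli lemma along $t=j^k$, with $k$ large. Between consecutive such times the average changes by $O(1/j)$.
\end{proof}

Finally we indicate where the special masses were used. For them the unfolding of Lemma \ref{unfold} removes the discontinuity at the collisions of three balls, and the remaining singularities satisfy \eqref{align}. For general decreasing masses the triple collisions are true discontinuities, and the analogue of \eqref{align} fails on part of them \cite{LW,HT}. Both Lemma \ref{thick} and Proposition \ref{step} depend on this inequality, and we do not know how to replace it.

\end{document}
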